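\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
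\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmk*}{Remark}

\title{Tensor factorization of motives for unitary Shimura varieties over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a Shimura variety attached to a group over a totally real field $F$, the Galois representations in cohomology are built from tensor products over the real places of $F$. The Tate conjecture predicts that the underlying motives factor in the same way. We prove such a factorization, in Andr\'e's category of motives, for holomorphic theta lifts of Hilbert modular forms of even parallel weight $n\geq 4$ to unitary groups in $n$ variables. For a Hilbert modular form with no extra symmetries, and under a local condition, the motive of the lift is the tensor product of the motives of the form on two quaternionic Shimura varieties. The real places are divided between the two factors according to the signature modulo $4$. When $F$ is real quadratic, both factors can be taken from Shimura curves. The resulting Tate classes are absolute Hodge classes, and they are algebraic if the standard conjecture of Lefschetz type holds.
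\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $d$, and let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A_F)$ of even parallel weight $n=2r+2$. Suppose that $\pi$ has a Jacquet--Langlands transfer $\pi_B$ to a quaternion algebra $B$, and let $\Sigma_B$ be the set of real places at which $B$ splits. Then $\pi_B$ cuts out a motive $M(\pi,B)$ of rank $2^{|\Sigma_B|}$ from the Shimura variety of $B$. On an open subgroup of $\Gal(\overline\Q/\Q)$, and up to twist, its $\ell$-adic realization is
\begin{equation}\label{eq:tensor}
\bigotimes_{v\in\Sigma_B}\rho_\pi^v,
\end{equation}
where $\rho_\pi^v$ is the conjugate by $v$ of the two-dimensional Galois representation of $\pi$ \cite{BL,Reimann,Nekovar}.

Call two quaternion algebras $B_1,B_2$ \emph{complementary} if exactly one of them splits at each real place, and suppose that $\pi$ transfers to both. If the full product $\bigotimes_{v|\infty}\rho^v_\pi$ occurs in the cohomology of a Shimura variety $S$, then the Tate conjecture predicts an algebraic correspondence that induces an embedding
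\begin{equation}\label{eq:predicted}
M(\pi,B_1)\otimes M(\pi,B_2)\hookrightarrow H^\ast(S),
\end{equation}
up to twist. For a Hilbert modular surface and $n=2$, the corresponding statement about Hodge structures is Oda's conjecture \cite{Oda}. Factorizations of this kind are central to the plectic program of Nekov\'a\v r and Scholl \cite{NS}. They are hard to construct because $S$ is the quotient of a product of domains by an \emph{irreducible} lattice, so that $S$ itself does not factor.

We construct \eqref{eq:predicted} as a motivated correspondence, in the sense of Andr\'e \cite{Andre}, for a family of unitary Shimura varieties. Assume from now on that $n\geq4$. Let $E/F$ be a CM extension, and let $D$ be a totally definite quaternion algebra over $F$ containing $E$. Let $V$ be a hermitian space of dimension $n$ over $E$ whose signatures $(p_v,q_v)$ satisfy $p_v,q_v\geq1$ for all $v|\infty$. We attach to these data two quaternion algebras:
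\begin{equation}\label{eq:Bi}
B_1=\bigl(E/F,\ (-1)^{n/2}\det V\bigr),\qquad [B_2]=[B_1]+[D]\ \text{ in the Brauer group of }F.
\end{equation}
They are complementary, because
\[
\Sigma_{B_1}=\{v: p_v-q_v\equiv0 \bmod 4\},\qquad \Sigma_{B_2}=\{v: p_v-q_v\equiv2 \bmod 4\}.
\]
\emph{We assume throughout that $\pi$ transfers to $B_1$ and $B_2$.} It then also transfers to $D$.

Let $S_V$ denote a connected Shimura variety for $\SU(V)$ of sufficiently small level. The norm form makes $D$ a hermitian plane over $E$, and $\SU(D)$ is the group $D^1$ of elements of norm one. Theta lifting of $\pi_D$ from $\SU(D)$ to $\SU(V)$ produces a space $\Omega(V,\pi)$ of holomorphic forms of degree
\[
w=d(n-1)
\]
on the varieties $S_V$; see (\ref{sss:Omega}). These forms extend to smooth compactifications. Their classes therefore lie in the pure part $h^w(S_V)$ of $H^w(S_V)$, which is an Andr\'e motive.

We call $\pi$ \emph{non-exceptional} if, for some $\ell$, the representation $\bigotimes_{v|\infty}\rho_\pi^v$ is irreducible on every open subgroup. By Goursat's lemma, this holds when $\pi$ has no complex multiplication and no two of the $\Ad\rho_\pi^v$ agree on an open subgroup. For example, it holds if $\pi$ is Steinberg at one place above a totally split prime and unramified at the other places above that prime.

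\begin{theo}[Theorem \ref{thm:main}]\label{thm:A}
The space $\Omega(V,\pi)$ is nonzero. If $\pi$ is non-exceptional, then the submotive of $h^w(S_V)$, with complex coefficients, generated by any nonzero $\omega\in\Omega(V,\pi)$ is isomorphic to
\[
M(\pi,B_1)\otimes M(\pi,B_2)(-dr).
\]
\end{theo}

Every complementary pair arises from \eqref{eq:Bi}, and so we obtain the following realization of \eqref{eq:predicted}.

\begin{theo}\label{thm:B}
Let $B_1,B_2$ be any complementary quaternion algebras over $F$. Let $\pi$ be non-exceptional of even parallel weight $n\geq4$, with transfers to $B_1$ and $B_2$ whose finite parts are defined over a number field $k\subset\C$. Then there is a hermitian space $V$, of signature $(\frac n2,\frac n2)$ on $\Sigma_{B_1}$ and $(\frac n2+1,\frac n2-1)$ on $\Sigma_{B_2}$, and a motivated cycle $\xi$ with coefficients in $k$ that induces an embedding
\[
\xi_\ast: M(\pi,B_1)\otimes M(\pi,B_2)(-dr)\hookrightarrow h^w(S_V).
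\]
In particular:
\begin{enumerate}
\item $\xi$ is an absolute Hodge class, and one open subgroup of $\Gal(\overline\Q/\Q)$ fixes all of its $\ell$-adic realizations.
\item $\xi$ is algebraic if the standard conjecture of Lefschetz type holds.
\end{enumerate}
\end{theo}

In the smallest case, $F$ is real quadratic, $n=4$, and each $B_i$ is split at one real place. Then $S_V$ is a sevenfold with real group $\SU(2,2)\times\SU(3,1)$. Theorem \ref{thm:B} factors a rank four motive in $H^6(S_V)$ into two rank two motives coming from Shimura curves.

The algebras \eqref{eq:Bi} depend on $V$ only through its determinant. Hence we also get motivated correspondences between unitary Shimura varieties of different dimensions, such as those of $\SU(5,1)$ and $\SU(3,3)$.

\begin{theo}\label{thm:C}
Let $V$ and $V'$ be as above, with the same determinant and possibly different signatures. Then any two nonzero forms in $\Omega(V,\pi)$ and $\Omega(V',\pi)$ generate isomorphic motives. Here $\pi$ may be exceptional.
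\end{theo}

\begin{rmk*}
\begin{enumerate}
\item For exceptional $\pi$, Theorem \ref{thm:A} holds with the tensor product replaced by its unique irreducible summand that contains a class of Hodge type $(w,0)$.
\item We do not prove \eqref{eq:predicted} for Hilbert modular varieties, and the method does not reach weight two. When $V$ is split, Theorem \ref{thm:A} identifies the motive of the theta lift with a twist of $M(\pi,M_2(F))$. Thus, for non-exceptional $\pi$ and $n\geq 4$, the Hilbert modular case of \eqref{eq:predicted} in Andr\'e's category is equivalent to the conclusion of Theorem \ref{thm:C} for $V$ and a split space $V'$. We leave this open when the determinants differ.
\end{enumerate}
\end{rmk*}

\subsection*{Overview of the proofs}
Let $S_1$ and $S_2$ be connected Shimura varieties for $B_1$ and $B_2$. We connect $S_V$ to $S_1\times S_2$ through the Shimura variety $S_W$ of the skew-hermitian $D$-space $W=V\otimes_ED$, whose real group is $\SO^\ast(2n)^d$:
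\begin{equation}\label{eq:zigzag}
S_V\longrightarrow \overline S_W\longleftarrow A\longrightarrow S_1\times S_2 .
\end{equation}
Here $\overline S_W$ is a toroidal compactification, and $A$ is an abelian scheme that covers a boundary stratum. Whatever the signatures of $V$, the space $W$ is the sum of $r$ hyperbolic planes and a plane $W_0$ whose isometry group is isogenous to $B_1^1\times B_2^1$. At each real place this is the isogeny between $\SO^\ast(4)$ and $\SL_2(\R)\times\SU(2)$, but the noncompact factor belongs to $B_1$ at some places and to $B_2$ at the others. So the irreducible variety $S_W$ has a boundary component that is a product.

The forms in $\Omega(V,\pi)$ are restrictions of holomorphic $w$-forms on $\overline S_W$, namely the nontempered theta lifts of $\pi_D$ to $W$. The restriction of such a form to $A$ is its constant term. By the tower property this is the theta lift of $\pi_D$ to $W_0$, which is $\pi_{B_1}\boxtimes\pi_{B_2}$.

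It remains to show that restriction to the boundary loses no part of the \emph{motive} generated by the form. The kernel of restriction to the boundary is a submotive, and the Petersson product on holomorphic forms is an intersection pairing. It is therefore enough to prove that the theta lifts are orthogonal to all holomorphic forms with vanishing constant terms. We deduce this from a uniqueness statement, Proposition \ref{prop:unique}, which is proved with Fourier--Jacobi coefficients. No endoscopic classification is used, and neither is any description of the Galois action on the cohomology of $S_V$ or $S_W$.

\subsection*{Comparison with previous work}
The numerical consequences of \eqref{eq:predicted} for quaternionic Shimura varieties are the period relations conjectured by Shimura, which were studied by Harris \cite{Harris} and Yoshida \cite{Yoshida}. Guitart and Molina \cite{GM} give further evidence for Oda's conjecture by means of $L$-values. Period relations do not show that an isomorphism of Hodge structures is Galois equivariant. Logan \cite{Logan} finds the predicted correspondences by explicit computation for a number of Hilbert modular surfaces of geometric genus one. Apart from individual examples such as these, we know of no earlier case in which \eqref{eq:predicted} is realized by an absolute Hodge class, with $\pi$ non-CM and both $\Sigma_{B_i}$ nonempty.

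Ichino and Prasanna \cite{IP2} introduced the use of nontempered cohomology on a larger Shimura variety to construct Hodge classes. They treated the Jacquet--Langlands correspondence between algebras split at the \emph{same} real places. Sweeting \cite{Sweeting} used this technique for Yoshida lifts. In both papers the two motives being compared are indexed by the same real places. The plane $W_0$, and the theta lift to it, are taken from \cite{IP1}.

Several other ingredients are classical. Holomorphic forms given by theta series were studied by Anderson \cite{Anderson}, and the density argument in Proposition \ref{prop:restrict} is that of Oda and Clozel--Venkataramana \cite{CV}. The tower property is due to Rallis \cite{Rallis}. For the relation between constant terms and the toroidal boundary, see Ma \cite{Ma}. Proposition \ref{prop:unique} is a variant of the results of Freitag, Howe, and J.-S. Li on singular forms; cf.\ \cite{Li}.

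\subsection*{Organization of the paper}
In \S\ref{sec:prelim} we fix conventions for motives and define $M(\pi,B)$. The variety $S_W$ and its boundary are described in \S\ref{sec:geometry}. In \S\ref{sec:theta} we construct the theta lifts and prove the orthogonality statement. The main theorems are proved in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notations}
\subsubsection{}
We write $\A=F_\infty\times\A_f$ for the adeles of $F$, and fix a nontrivial character $\psi$ of $F\backslash\A$. Unless stated otherwise, $v$ runs over the real places of $F$. We put
\[
l=n-2=2r,\qquad R=\bigotimes_v\Sym^l\C^2 .
\]
For every quaternion algebra $B$ over $F$, we view $R$ as a representation of $\Res_{F/\Q}PB^\times$. It is defined over $\Q$ because $l$ is even. Arithmetic groups are neat congruence subgroups, and we shrink them when necessary.

\subsection{Motives}
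\subsubsection{}\label{sss:andre}
A \emph{motive} is an object of Andr\'e's category over $\C$, and we identify it with its Betti realization. We use the following facts from \cite[Theorems 0.4 and 0.6.2, \S\S2.1 and 2.5]{Andre}. The category is Tannakian and semisimple. Hodge classes on abelian varieties are motivated. Motivated cycles are absolute Hodge classes, and on a variety over $\overline\Q$ each of them is defined over a number field. They are algebraic if the standard conjecture of Lefschetz type holds.

We usually extend coefficients to $\C$. Then submotives are the subspaces stable under the complex points of the motivic Galois group, and morphisms respect the Hodge decomposition. We write $\langle x\rangle$ for the submotive generated by a class $x$. By semisimplicity:
\begin{equation}\label{eq:top}
\text{if $x$ has type $(w,0)$, then every nonzero submotive of $\langle x\rangle$ contains a nonzero class of type $(w,0)$.}
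\end{equation}

\subsubsection{}
Let $Y$ be a smooth quasi-projective variety with smooth compactification $\overline Y$. We write $h^j(Y)$ for the image of $H^j(\overline Y)$ in $H^j(Y)$. By \cite{Deligne}, this is the part of lowest weight, and it is the cokernel of a Gysin map. So it is a motive. The space $H^{j,0}(\overline Y)$ injects into it. Pullbacks, cup products, and proper pushforwards are morphisms of these motives, as one sees by choosing compatible compactifications.

If $a:A\to Y$ is an abelian scheme, then the eigenspaces of multiplication by an integer give a decomposition $H^j(A)=\bigoplus_iH^{j-i}(Y,R^ia_\ast\Q)$. We say that a pure variation of Hodge structure $\LL$ on $Y$ is \emph{of abelian type} if, on a finite \'etale cover, it is a direct summand of a sum of variations $R^ia_\ast\Q(t)$. We write $h^j(Y,\LL)$ for the part of lowest weight in $H^j(Y,\LL)$. The next lemma is standard.

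\begin{lemma}\label{lem:VHS}
For $\LL$ of abelian type, $h^j(Y,\LL)$ is a motive. Morphisms of variations, pullbacks, and exterior products induce morphisms of motives.
\end{lemma}
\begin{proof}
Taking invariants under a finite group, we may pass to a Galois cover, and we may assume $Y$ connected. For $\LL=R^ia_\ast\Q(t)$, the space $h^j(Y,\LL)$ is a submotive of $h^{i+j}(A)(t)$, compatibly with pullbacks and exterior products. So it suffices to show that a morphism $R^ia_\ast\Q\to R^{i'}a'_\ast\Q(t)$ induces a morphism of motives.

Such a morphism is a flat family of Hodge classes on the fibers of $A\times_YA'$. Its value on one fiber is motivated. By the theorem of the fixed part \cite{Deligne}, this value lies in the image of $h^\ast(A\times_YA')$. By semisimplicity it lifts to a motivated class there, which we may project to the summand $H^0(Y,R^\ast)$. The induced map is then the composite of a pullback, cup product with this class, and a proper pushforward.
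\end{proof}

\subsection{Motives of quaternionic modular forms}
\subsubsection{}\label{sss:MB}
Suppose that $\pi$ transfers to $B$. The Shimura datum of $\Res_{F/\Q}PB^\times$ is adjoint and of abelian type. So $R$ defines a variation $\LL_B$ of weight zero and of abelian type on its Shimura varieties $\mathrm{Sh}_K$. We set
\[
M(\pi,B)=\Hom_{PB^\times(\A_f)}\Bigl(\pi_{B,f},\ \varinjlim_K h^{|\Sigma_B|}(\mathrm{Sh}_K,\LL_B)\Bigr).
\]
By the Eichler--Shimura isomorphism, its Hodge decomposition is a tensor product over $v\in\Sigma_B$ of planes of type $\{(r+1,-r),(-r,r+1)\}$. If $\Sigma_B$ is empty, it is the unit motive.

Let $e_B$ span the last step of the Hodge filtration. Let $f$ be a holomorphic form in $\pi_B$, restricted to a connected Shimura variety $S$ for $B^1$. Then the Eichler--Shimura class of $f$ is the image of $e_B$ under a morphism $M(\pi,B)\to h^{|\Sigma_B|}(S,\LL_B)$: evaluate at a vector of $\pi_{B,f}$ and pull back to $S$.

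\subsubsection{}\label{sss:M}
With $B_1,B_2$ as in \eqref{eq:Bi}, put
\[
M=M(\pi,B_1)\otimes M(\pi,B_2)(-dr),\qquad e=e_{B_1}\otimes e_{B_2},\qquad M^+=\langle e\rangle .
\]
The motive $M$ has weight $d+2dr=w$, and $e$ spans $M^{w,0}$. Hence $M^+$ is irreducible by \eqref{eq:top}. Every submotive of $M$ has an $\ell$-adic realization that is stable under an open subgroup of $\Gal(\overline\Q/\Q)$. So \eqref{eq:tensor} shows that $M^+=M$ if $\pi$ is non-exceptional.

\section{Skew-hermitian spaces and their Shimura varieties}\label{sec:geometry}

\subsection{The spaces $W$ and $W_0$}
\subsubsection{}
Fix a nonzero $\delta\in E$ of trace zero. For a hermitian space $V$ with form $h$, we make $V\otimes_ED$ a skew-hermitian right $D$-space by
\[
\langle x\otimes a,y\otimes b\rangle=\bar a\,\delta\, h(x,y)\,b .
\]
If $h$ is diagonal with entries $a_i\in F^\times$, we denote this space by $[a_1,\dots,a_m]$. The space $[1,-1]$ is a hyperbolic plane.

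We recall the structure of $[1,-c]$ from \cite[\S2.2]{IP1}. Let $B_1'=(E/F,c)$ and $[B_2']=[B_1']+[D]$. Then the connected similitude group of $[1,-c]$ is
\begin{equation}\label{eq:GU}
(B_1'^\times\times B_2'^\times)/F^\times,\qquad\text{with similitude character }(b_1,b_2)\mapsto\Nrd(b_1)\Nrd(b_2).
\end{equation}
From now on, put
\[
W=V\otimes_ED,\qquad W_0=[1,-c]\quad\text{with } c=(-1)^{n/2}\det V .
\]
For $W_0$, the algebras in \eqref{eq:GU} are $B_1$ and $B_2$.

\begin{lemma}\label{lem:witt}
The space $W$ is the orthogonal sum of $W_0$ and $r$ hyperbolic planes.
\end{lemma}
\begin{proof}
Since $D$ is totally definite, the two algebras in \eqref{eq:GU} are complementary for every $c$. So any $t\in F^\times$ is a product $t_1t_2$, where $t_i$ is positive at the real places at which $B_i'$ ramifies. By the Hasse--Schilling theorem, $t_i$ is a reduced norm from $B_i'$, and hence $t$ is a similitude factor. Therefore
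\[
[a,b]\cong[ta,tb]\qquad\text{for all }a,b,t\in F^\times .
\]
Write $W=[a_1,\dots,a_n]$. Apply this to the pairs of positions $(1,2),(2,3),\dots,(n-1,n)$ in turn, so that the first $n-1$ entries become $1,-1,\dots,1,-1,1$. Each step changes the product of the entries by a square. So the last entry becomes $-c$ up to a square.
\end{proof}

\subsection{Holomorphic forms}
\subsubsection{}
The following notation applies to any skew-hermitian space $W$ of dimension $m$ over $D$. Objects attached to $W'$ or $W_0$ carry the same decoration as the space.

Let $G$ be the connected isometry group of $W$. Then $G(F_v)=\SO^\ast(2m)$ is connected, and $G(F)$ is dense in $G(F_\infty)$. The reduced trace of the form makes $W$ a symplectic $F$-space, on which $G\times D^1$ acts. We have
\[
W\otimes_{F,v}\C=U_v\otimes\C^2,
\]
where $U_v$ is a quadratic space of dimension $2m$, the group $G$ acts on $U_v$, and $D^1$ acts on $\C^2$. The hermitian domain of $G$ is $\cD=\prod_v\cD_v$. Here $\cD_v$ is the set of maximal isotropic subspaces $L_v\subset U_v$ for which $L_v\otimes\C^2$ is a positive Lagrangian, with the sign convention determined by $\psi_v$. We also write $L_v$ for the tautological bundle, so that $\Omega^1_{\cD_v}=\wedge^2L_v$.

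Put
\[
\cE=\bigotimes_v\bigl(\Sym^lL_v\otimes\det L_v\bigr).
\]
Let $\cM$ be the space of holomorphic sections of $\cE$ on $\cD$ that are invariant under some arithmetic subgroup of $G(F)$.

\subsubsection{}
Return to $W=V\otimes_ED$, so that $m=n$. For a vector space $L$ of dimension $n$, define a $\GL(L)$-equivariant map $\iota:\Sym^{n-2}L\otimes\det L\to\wedge^{n-1}(\wedge^2L)$ by
\begin{equation}\label{eq:iota}
\iota\bigl(x^{n-2}\otimes(x\wedge x_2\wedge\dots\wedge x_n)\bigr)=\bigwedge_{i=2}^n(x\wedge x_i).
\end{equation}
This is well defined. Indeed, for a fixed element of $\det L$, the right side is a regular function of $x\neq0$ that is homogeneous of degree $n-2$, and hence a polynomial. The map is injective because its source is irreducible. Taking the product over $v$, we identify $\cE$ with a direct summand of $\Omega^w_\cD$. Thus $\cM$ becomes a subspace of the space $\cH$ of all holomorphic $w$-forms on $\cD$ that are invariant under some arithmetic subgroup.

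Let $S_W=\Gamma\backslash\cD$, and let $\overline S_W$ be a smooth projective toroidal compactification \cite{AMRT}. Let $\lambda$ be the first Chern class of its log canonical bundle. Define a pairing on $H^w(\overline S_W)$ by
\[
Q(x,y)=\int_{\overline S_W}x\cup y\cup\lambda^{\dim S_W-w}.
\]
Up to a Tate twist, $Q$ is a morphism of motives.

\begin{lemma}\label{lem:extend}
We have $\cH^\Gamma=H^{w,0}(\overline S_W)$. On this space, $Q(\omega,\overline{\omega'})$ is a nonzero constant times the Petersson product of $\omega$ and $\omega'$.
\end{lemma}
\begin{proof}
The boundary of the Baily--Borel compactification has codimension
\[
d\binom n2-d\binom{n-2}2=d(2n-3)>w+1 .
\]
By Flenner's theorem \cite{Flenner}, a holomorphic $p$-form on the smooth locus of a normal variety extends to any resolution, provided that the singular locus has codimension greater than $p+1$. Together with Hartogs' theorem, this gives the first claim. By \cite[Theorems 1.4 and 3.1]{Mumford}, the powers of a suitable invariant K\"ahler form represent the powers of $\lambda$ as currents. Holomorphic forms are primitive, so the second claim follows.
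\end{proof}

After dividing by volumes, the Petersson product is a $G(F)$-invariant inner product on $\cH$.

\subsection{The boundary}
\subsubsection{}\label{sss:siegel}
Let $X\subset W$ be a totally isotropic $D$-subspace of dimension $s$, where $1\leq s\leq r$, and write $W=X\oplus W'\oplus X^\ast$. The stabilizer of $X$ is $(\GL_D(X)\times G')\ltimes N$. The center $Z$ of $N$ is the space of hermitian $s\times s$ matrices over $D$, and $N/Z\cong (W')^s$.

Write $X\otimes_{F,v}\C=I_v\otimes\C^2$, where $I_v\subset U_v$ has dimension $2s$. By positivity, $L_v\cap I_v=0$. So there is an exact sequence
\begin{equation}\label{eq:LI}
0\longrightarrow L_v'\longrightarrow L_v\longrightarrow I_v^\ast\longrightarrow0,\qquad L'_v=L_v\cap I_v^\perp,
\end{equation}
and $L_v'$ maps isomorphically onto a point of $\cD'_v$. The realization of $\cD$ as a Siegel domain factors this map as
\[
\cD\longrightarrow\cD^\flat\longrightarrow\cD' .
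\]
The fibers of the first map are tube domains in $Z\otimes_\Q\C$, and the fibers of the second are the orbits of $(N/Z)(F_\infty)$. At the place $v$, the cotangent bundles of $\cD'$ and $\cD^\flat$ are the subbundles
\begin{equation}\label{eq:cot}
\wedge^2L_v'\ \subset\ L'_v\wedge L_v\ \subset\ \wedge^2L_v .
\end{equation}
The relative cotangent bundle of $\cD^\flat\to\cD'$ at $v$ is therefore $L_v'\otimes I_v^\ast$. Every $\omega\in\cH$ has a Fourier expansion along $Z(F_\infty)$, and we write $\omega_X$ for its constant term.

\subsubsection{}\label{sss:stratum}
Now take $s=r$ and $W'=W_0$, which is possible by Lemma \ref{lem:witt}. By \eqref{eq:GU}, $U_{0,v}$ is the tensor product of the standard representations of $B_1^1$ and $B_2^1$. If $v\in\Sigma_{B_i}$, then
\begin{equation}\label{eq:L0}
L_{0,v}=\mathcal L_v\otimes\C^2,
\end{equation}
where $\mathcal L_v$ is a line in the standard representation of $B_i^1$ that varies in a half-plane, and $\C^2$ is the standard representation of the other factor. So for arithmetic subgroups $\Gamma_i\subset B_i^1$, we have
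\[
(\Gamma_1\times\Gamma_2)\backslash\cD_0=S_1\times S_2,
\]
where $S_i$ is a connected Shimura variety for $B_i^1$. Let $\Lambda\subset(N/Z)(F)$ be a lattice stable under $\Gamma_1\times\Gamma_2$. The quotient of $\cD^\flat$ by $(\Gamma_1\times\Gamma_2)\ltimes\Lambda$ is an abelian scheme
\[
a:A\to S_1\times S_2,\qquad\text{with}\quad R^1a_\ast\C=\bigoplus_vU_{0,v}\otimes I_v^\ast .
\]
Suppose that $\Gamma_1$, $\Gamma_2$, and $\Lambda$ are small enough. Then a top-dimensional cone at the cusp $X$ defines a morphism of varieties $\beta:A\to\overline S_W$ onto a boundary stratum \cite{AMRT,Pink}. For $g\in G(F)$, the cusp $gX$ gives in the same way a morphism $\beta_g:A_g\to\overline S_W$, where $A_g$ is another quotient of $\cD^\flat$ of this kind.

\begin{lemma}\label{lem:boundary}
For $\omega\in\cH^\Gamma$, the pullback of $\beta_g^\ast\omega$ to $\cD$ is $(g^\ast\omega)_X$.
\end{lemma}
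\begin{proof}
We may take $g=1$. Near the stratum there are local coordinates $(q_i,b)$, where $b\in\cD^\flat$, the $q_i$ are toric coordinates, and $Z(F_\infty)$ acts by rotating the $q_i$. The stratum is the locus where all $q_i$ vanish. By Lemma \ref{lem:extend}, $\omega$ is holomorphic in these coordinates. Averaging over the rotations removes every term of its Taylor series that involves some $q_i$ or $dq_i$. What remains is the restriction of $\omega$ to the stratum.
\end{proof}

\section{Theta lifts}\label{sec:theta}

\subsection{Construction}
\subsubsection{}
Let $W$ be any skew-hermitian space over $D$. Let $\cS=\cS_\infty\otimes\cS_f$ be the Weil representation of $G(\A)\times D^1(\A)$ attached to $\psi$ \cite{Kudla}, and let $\theta:\cS\to\C$ be the theta functional.

The space $U_v\otimes\C^2$ acts on $\cS_v$ through the Heisenberg Lie algebra. For $L_v\in\cD_v$, the vectors killed by $L_v\otimes\C^2$ form a line, which is spanned by a Gaussian $\varphi_{L_v}$. These lines form a holomorphic bundle isomorphic to $(\det L_v)^{-1}$, on which $D^1(F_v)$ acts trivially. For fixed $y\in\C^2$, the operators $u\otimes y$ with $u\in U_v$ commute with one another. Hence the vector
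\begin{equation}\label{eq:harmonic}
(u\otimes y)^l\varphi_{L_v}\in\cS_v
\end{equation}
depends only on the class of $u$ in $U_v/L_v=L_v^\ast$. It is homogeneous of degree $l$ in $u$ and in $y$. Taking the product over $v$, we obtain for each $\rho\in R$ a holomorphic section $\varphi(\rho)$ of $\cE\otimes\cS_\infty$. This section is invariant under $G(F_\infty)$, and $\rho\mapsto\varphi(\rho)$ is linear and $D^1(F_\infty)$-equivariant.

\subsubsection{}
Let $\cA$ be the space of locally constant functions $f:D^1(\A_f)\to R$ such that $f(\gamma h)=\gamma f(h)$ for all $\gamma\in D^1(F)$. It is an admissible semisimple representation of $D^1(\A_f)$. For $\phi\in\cS_f$ and $f\in\cA$, define
\begin{equation}\label{eq:Theta}
\Theta(\phi,f)=\int_{D^1(F)\backslash D^1(\A_f)}\theta\bigl(\varphi(f(h))\otimes h\phi\bigr)\,dh\ \in\ \cM .
\end{equation}
The integral is a finite sum. The map $\Theta:\cS_f\otimes\cA\to\cM$ is $G(F)$-equivariant and $D^1(\A_f)$-invariant.

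Let $\cA_\pi\subset\cA$ be the subspace obtained by restricting the $R$-valued automorphic forms in $\pi_D$.

\begin{lemma}\label{lem:isotypic}
If $\tau\subset\cA_\pi$ is irreducible, then every $D^1(\A_f)$-equivariant map $\tau\to\cA$ has image in $\cA_\pi$.
\end{lemma}
\begin{proof}
The space $\cA$ is the sum of the spaces $\cA_{\pi'}$, where $\pi'$ runs over cuspidal representations of $\GL_2(\A)$ of weight $n$ that transfer to $D$. If $\cA_{\pi'}$ has a constituent isomorphic to $\tau$, then $\Ad\pi'$ and $\Ad\pi$ agree at almost all places. By \cite[Theorem 4.1.2]{Ramakrishnan}, $\pi'$ is then a twist of $\pi$ by a character, and so $\cA_{\pi'}=\cA_\pi$.
\end{proof}

\subsection{Constant terms}
\subsubsection{}\label{sss:mixed}
In the setting of (\ref{sss:siegel}) we use the mixed model. Its elements are Schwartz functions on $X^\ast(\A)$ with values in the Weil representation $\cS'$ of $W'$, and
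\[
\theta(\Phi)=\sum_{x\in X^\ast}\theta'(\Phi(x)).
\]
With a suitable normalization, a hermitian matrix $z\in Z(\A)$ multiplies $\Phi(x)$ by $\psi({}^t\bar xzx)$. For $x\in X^\ast$, this character of $Z(\A)$ is trivial only when $x=0$. We trivialize $\det I_v^\ast$, so that \eqref{eq:LI} makes $\cE'$ a subbundle of $\cE$.

\begin{prop}\label{prop:tower}
There is a constant $C\neq0$ such that $\Theta(\phi,f)_X=C\cdot\Theta'(\phi(0),f)$ for all $\phi$ and $f$.
\end{prop}
\begin{proof}
The constant term is the contribution of $x=0$. Evaluation at $0$ is $D^1$-equivariant, and it intertwines the Heisenberg action of $X^\perp$ with that of $W'=X^\perp/X$. So the nonzero vector $\varphi_{L_v}(0)$ is a multiple of $\varphi_{L'_v}$. This gives an isomorphism $\det L_v\cong\det L'_v$. Its ratio to the isomorphism given by \eqref{eq:LI} is a holomorphic function that is invariant under $(G'\ltimes N)(F_v)$, and is therefore constant.

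Since $U_v=L_v+I_v^\perp$, we may take $u\in I_v^\perp$ in \eqref{eq:harmonic}. The value at $0$ is then $(u'\otimes y)^l\varphi_{L_v}(0)$, where $u'$ is the image of $u$ in $U_v'$. Thus $\varphi(\rho)(0)=C\varphi'(\rho)$, and the proposition follows from \eqref{eq:Theta}.
\end{proof}

\subsection{The lift to $W_0$}
\subsubsection{}
By \eqref{eq:L0}, the factor of $\cE_0$ at $v$ is $\mathcal L_v^{\,n}\otimes\Sym^l\C^2$. So sections of $\cE_0$ are holomorphic modular forms of parallel weight $n$ on $B_1^1\times B_2^1$. We need the following form of the Jacquet--Langlands--Shimizu correspondence.

\begin{thm}[Ichino--Prasanna {\cite[Chapter 4]{IP1}}]\label{thm:IP}
The similitude theta lift of $\pi_D$ to the group $(B_1^\times\times B_2^\times)/F^\times$ of $W_0$ is $\pi_{B_1}\boxtimes\pi_{B_2}$. In particular, it is nonzero.
\end{thm}

\begin{prop}\label{prop:shimizu}
Let $f\in\cA_\pi$.
\begin{enumerate}
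\item For every $\phi\in\cS_{0,f}$, the form $\Theta_0(\phi,f)$ is a finite sum of products $f_1\otimes f_2$, where $f_i$ is the restriction to $S_i$ of a holomorphic form in $\pi_{B_i}$.
\item If $\Theta_0(\phi,f)=0$ for all $\phi$, then $f=0$.
\end{enumerate}
\end{prop}
\begin{proof}
The similitude lift restricts to the isometry lift, so (1) follows from Theorem \ref{thm:IP}.

For (2), let $\mathcal N$ be the space of restrictions $\alpha$ to $D^1(\A)$ of forms in $\pi_D$ such that
\[
\int_{D^1(F)\backslash D^1(\A)}\theta(h\Phi)\,\alpha(h)\,dh=0\qquad\text{for all }\Phi\in\cS_0 .
\]
The $R$-isotypic part of $\cS_{0,\infty}$ is irreducible under $G_0(F_\infty)\times D^1(F_\infty)$ \cite{Howe}. So the products of the vectors \eqref{eq:harmonic} span a dense subspace of it. The hypothesis of (2) therefore says that the scalar components of $f$ lie in $\mathcal N$, and we must show that $\mathcal N=0$.

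The space $\mathcal N$ is stable under $D^1(\A)$. It is also stable under conjugation by any $\gamma\in D^\times$. Indeed, by the proof of Lemma \ref{lem:witt}, $W_0$ has a similitude $g$ with factor $\Nrd\gamma$. Then $x\mapsto gx\gamma^{-1}$ is a rational symplectic transformation, so it preserves $\theta$, and it normalizes $D^1$ through conjugation by $\gamma$.

Let $\Pi$ be the sum of the twists of $\pi_D$ by quadratic Hecke characters. Let $\Pi'\subset\Pi$ consist of the forms all of whose right translates restrict to elements of $\mathcal N$. This is a subrepresentation that is stable under quadratic twists. Suppose that a form in $\pi_D$, fixed by a compact open subgroup $K$, restricts to a nonzero element of $\mathcal N$. Multiply it by the characteristic function of $D^\times\A^\times D^1(\A)K$, which is a finite linear combination of quadratic characters. By the previous paragraph, the product is a nonzero element of $\Pi'$. By multiplicity one, $\Pi'$ contains some twist of $\pi_D$, and hence contains $\pi_D$. Then every similitude lift of a form in $\pi_D$ vanishes at the identity. This contradicts Theorem \ref{thm:IP}.
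\end{proof}

\subsection{Uniqueness and orthogonality}
\subsubsection{}
For the rest of the paper, $W=V\otimes_ED$.

\begin{prop}\label{prop:unique}
Let $\tau\subset\cA_\pi$ be irreducible, and let $T:\cS_f\otimes\tau\to\cM$ be a linear map that is $G(F)$-equivariant and $D^1(\A_f)$-invariant. Then there is an equivariant map $\varepsilon:\tau\to\cA_\pi$ such that $T(\phi,f)=\Theta(\phi,\varepsilon f)$ for all $\phi$ and $f$.
\end{prop}
\begin{proof}
Let $\mathcal T$ be the space of all such maps $T$. By Lemma \ref{lem:isotypic} and Frobenius reciprocity,
\[
\Hom_{D^1(\A_f)}(\tau,\cA_\pi)=\Hom_{D^1(\A_f)}(\tau,\cA)=\Hom_{D^1(F)}(\tau,R).
\]
This space is finite-dimensional. By Propositions \ref{prop:tower} and \ref{prop:shimizu}(2), the map $\varepsilon\mapsto\Theta(\,\cdot\,,\varepsilon\,\cdot\,)$ embeds it in $\mathcal T$. So it suffices to construct an injection $\mathcal T\to\Hom_{D^1(F)}(\tau,R)$.

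\emph{Step 1: reduction to one Fourier--Jacobi coefficient.} Take $s=1$ in (\ref{sss:siegel}). Then $X^\ast=D$ and $Z=F$, and $z\in Z(\A)$ multiplies $\Phi(x)$ by $\psi(z\Nrd x)$. Write the Fourier expansion along $Z$ as $T=\sum_{a\in F}T_a$, indexed so that the term $x$ of a theta series has index $\Nrd x$.

The sequence \eqref{eq:LI} gives $\cE$ a filtration, stable under the stabilizer of $X$, with graded pieces
\begin{equation}\label{eq:graded}
\Bigl(\bigotimes_v\det L_v\Bigr)\otimes\cF_{\boldsymbol i},\qquad
\cF_{\boldsymbol i}=\bigotimes_v\Sym^{i_v}L_v'\otimes\Sym^{l-i_v}I_v^\ast,\qquad 0\leq i_v\leq l.
\end{equation}
The top quotient is the piece with $\boldsymbol i=0$. Consider a section of \eqref{eq:graded} of index $a\neq0$ that is invariant under a lattice in $N(F)$. Over each point of $\cD'$, its components are theta functions on an abelian variety, for a line bundle whose hermitian form is $a$ times a polarization. Hence $T_a=0$ unless $a$ is zero or totally positive.

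Every totally positive $a$ is the reduced norm of an element of $D^\times=\GL_D(X)\subset G(F)$. So if $T_1=0$, then $T_a=0$ for all $a\neq0$. In that case every form in the image of $T$ is invariant under $Z(F_\infty)$ and its $G(F)$-conjugates, which generate $G(F_\infty)$. But $\cE$ has no nonzero invariant section. Thus $T$ is determined by $T_1$.

\emph{Step 2: the symmetries of $T_1$.} By equivariance under $Z(F)$, the coefficient $T_1(\phi,f)$ depends only on the restriction of $\phi$ to $D^1(\A_f)\subset X^\ast(\A_f)$. The group $D^1(\A_f)$ acts simply transitively on this set. Hence
\[
T_1(\phi,f)=\int_{D^1(\A_f)}t\bigl((h\phi)(1),hf\bigr)\,dh
\]
for a unique linear map $t$ from $\cS'_f\otimes\tau$ to sections of $\cE$ of index $1$. The map $t$ is equivariant for $(G'\ltimes N)(F)$, acting on $\cS_f'$ by the Heisenberg--Weil representation and trivially on $\tau$. It is also equivariant for the subgroup $D^1(F)\subset\GL_D(X)$, acting on both $\cS_f'$ and $\tau$. This is because the diagonal copy of $D^1$ in $\GL_D(X)\times D^1$ fixes the point $1\in X^\ast$.

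\emph{Step 3: theta decomposition.} The Jacobi theta functions $\theta'\bigl(\bigotimes_v\varphi_{L_v}(1)\otimes\phi'\bigr)$, for $\phi'\in\cS'_f$, are sections of $\bigotimes_v\det L_v$ of index $1$. Over each point of $\cD'$, they identify $\cS_f'$ with the space of all theta functions of index $1$. So the holomorphic sections of \eqref{eq:graded} of index $1$ that are invariant under some lattice in $N(F)$ form the space
\[
\cS'_f\otimes H^0(\cD',\cF_{\boldsymbol i}).
\]
This identification is equivariant for the groups in Step 2.

Suppose that $t$ takes values in some step of the filtration, and consider its image in the corresponding graded piece. The representation $\cS'_f$ of $N(F)$ is irreducible. By Schur's lemma, this image is $\mathrm{id}\otimes\mu_{\boldsymbol i}$ for a linear map
\[
\mu_{\boldsymbol i}:\tau\to H^0(\cD',\cF_{\boldsymbol i}).
\]
By Step 2, $\mu_{\boldsymbol i}$ is $D^1(F)$-equivariant and its values are invariant under $G'(F)$. By density, they are invariant under $G'(F_\infty)$. For $\boldsymbol i\neq0$, the bundle $\cF_{\boldsymbol i}$ has no nonzero invariant sections. For $\boldsymbol i=0$, the invariant sections form the space $\bigotimes_v\Sym^lI_v^\ast\cong R$.

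We conclude that $\mu_0\in\Hom_{D^1(F)}(\tau,R)$, and that $t=0$ if $\mu_0=0$. So $T\mapsto\mu_0$ is the required injection.
\end{proof}

\subsubsection{}
Let $\Omega(W,\pi)\subset\cM\subset\cH$ be the span of the forms $\Theta(\phi,f)$ with $f\in\cA_\pi$. It is nonzero by Propositions \ref{prop:tower} and \ref{prop:shimizu}(2). With $X$ of dimension $r$ as in (\ref{sss:stratum}), put
\[
\cK=\{\omega\in\cH:\ (g^\ast\omega)_X=0\text{ for all }g\in G(F)\}.
\]

\begin{cor}\label{cor:orth}
The spaces $\Omega(W,\pi)$ and $\cK$ are orthogonal for the Petersson product.
\end{cor}
\begin{proof}
The space $\cK$ is $G(F)$-stable, and each $\cH^\Gamma$ is finite-dimensional. So the orthogonal projection $\mathrm{pr}:\cH\to\cK$ exists and is $G(F)$-equivariant. The orthogonal projection $\cH\to\cM$ comes from an equivariant holomorphic map of bundles $\Omega^w_\cD\to\cE$. It therefore commutes with constant terms and preserves $\cK$. It follows that $\mathrm{pr}(\cM)\subset\cM$.

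Let $\tau\subset\cA_\pi$ be irreducible. By Proposition \ref{prop:unique}, there is a map $\varepsilon:\tau\to\cA_\pi$ with $\mathrm{pr}\,\Theta(\phi,f)=\Theta(\phi,\varepsilon f)$ for all $f\in\tau$. These forms lie in $\cK$. By Proposition \ref{prop:tower}, $\Theta_0(\phi(0),\varepsilon f)=0$ for all $\phi$. Hence $\varepsilon=0$ by Proposition \ref{prop:shimizu}(2).
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{The motive of a theta lift on $S_W$}
\subsubsection{}
Recall the motives $M^+\subset M$ and the class $e$ from (\ref{sss:M}).

\begin{prop}\label{prop:class}
Let $\omega\in\Omega(W,\pi)^\Gamma$ and $g\in G(F)$. There is a morphism of motives $\nu_g:M\to h^w(A_g)$ such that $\nu_g(e)=\beta_g^\ast[\omega]$.
\end{prop}
\begin{proof}
Since $\Omega(W,\pi)$ is stable under $G(F)$, we may take $g=1$. By Lemma \ref{lem:boundary} and Propositions \ref{prop:tower} and \ref{prop:shimizu}(1), the form $\beta^\ast\omega$ is the image under $\iota$ of a section $\sum f_1\otimes f_2$ of $\cE_0\subset\cE$.

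We compute $\iota$ on this subbundle, one place at a time. Let $x,x'$ be a basis of $L_{0,v}$. Let $\eta_1,\dots,\eta_l\in L_v$ lift a fixed basis $\bar\eta_1,\dots,\bar\eta_l$ of $I_v^\ast$. By \eqref{eq:iota},
\[
\iota\bigl(x^l\otimes(x\wedge x'\wedge\eta_1\wedge\dots\wedge\eta_l)\bigr)=(x\wedge x')\wedge\bigwedge_{j=1}^l(x\wedge\eta_j).
\]
By \eqref{eq:cot}, the first factor on the right is a generator of $\Omega^1_{\cD_{0,v}}$. The remaining factors restrict on the fibers of $A$ to the forms $x\otimes\bar\eta_j$. So $\beta^\ast\omega$ is a form of top degree on $S_1\times S_2$ with values in $R^{dl}a_\ast\C$. It is obtained from the Eichler--Shimura form of $\sum f_1\otimes f_2$ by applying the product over $v$ of the maps
\begin{equation}\label{eq:kappa}
\Sym^l\C^2\otimes\Sym^l\C^2\ \subset\ \Sym^lU_{0,v}\longrightarrow\wedge^l(U_{0,v}\otimes I_v^\ast),\qquad u^l\mapsto\bigwedge_j(u\otimes\bar\eta_j).
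\end{equation}

This product is a map of algebraic representations of $\Res_{F/\Q}G_0$, so it is a complex linear combination of such maps defined over $\Q$. Moreover $dl=2dr$. It is therefore a complex linear combination of morphisms of variations of Hodge structure
\[
(\LL_{B_1}\boxtimes\LL_{B_2})(-dr)\longrightarrow R^{dl}a_\ast\Q .
\]
By (\ref{sss:MB}) and Lemma \ref{lem:VHS}, each term $f_1\otimes f_2$ now gives morphisms of motives
\[
M\longrightarrow h^d\bigl(S_1\times S_2,\LL_{B_1}\boxtimes\LL_{B_2}\bigr)(-dr)\longrightarrow h^d\bigl(S_1\times S_2,R^{dl}a_\ast\C\bigr)\subset h^w(A).
\]
The sum of the composites sends $e$ to $\beta^\ast[\omega]$.
\end{proof}

\begin{thm}\label{thm:W}
For every $\omega\in\Omega(W,\pi)^\Gamma$, there is a unique morphism of motives $M^+\to H^w(\overline S_W)$ that sends $e$ to $[\omega]$.
\end{thm}
\begin{proof}
Uniqueness holds because $e$ generates $M^+$. Let $K\subset H^w(\overline S_W)$ be the intersection of the kernels of the maps $\beta_g^\ast$, for $g\in G(F)$. Finitely many elements $g_i$ suffice to define it, so $K$ is the kernel of a morphism of motives
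\[
\beta^\ast:H^w(\overline S_W)\longrightarrow\bigoplus_ih^w(A_{g_i}).
\]
In particular, $K$ is a submotive defined over $\Q$. A holomorphic form that extends to a smooth compactification of $A_g$ is determined by its class in $h^w(A_g)$. So Lemmas \ref{lem:extend} and \ref{lem:boundary} give $K^{w,0}=\cK^\Gamma$.

Let $K^\perp$ be the annihilator of $K$ under $Q$; it is a submotive. For $y\in K$, the number $Q(\omega,y)$ depends only on the component of $y$ in $K^{0,w}=\overline{\cK^\Gamma}$. It vanishes by Lemma \ref{lem:extend} and Corollary \ref{cor:orth}. Hence $\langle[\omega]\rangle\subset K^\perp$.

Suppose that $\langle[\omega]\rangle\cap K\neq0$. By \eqref{eq:top}, this intersection contains a nonzero holomorphic form $\omega'$. Then $\omega'\in K^\perp$ and $\overline{\omega'}\in K$, so $Q(\omega',\overline{\omega'})=0$. This contradicts Lemma \ref{lem:extend}.

Thus $\beta^\ast$ is injective on $\langle[\omega]\rangle$. By Proposition \ref{prop:class}, the image of $\langle[\omega]\rangle$ is $\nu(M^+)$, where $\nu=(\nu_{g_i})_i$. The required morphism is $(\beta^\ast)^{-1}\circ\nu$.
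\end{proof}

\subsection{Restriction to the unitary Shimura variety}
\subsubsection{}\label{sss:Omega}
The inclusion $\SU(V)\subset G$ induces a holomorphic embedding $\cD_V\subset\cD$ of hermitian domains, and hence morphisms $S_V\to S_W$. Along $\cD_V$, the action of $E$ on $V$ splits $L_v$ as $L_v^+\oplus L_v^-$, with summands of ranks $p_v$ and $q_v$. Restriction of one-forms is the projection
\[
\wedge^2L_v\longrightarrow L_v^+\otimes L_v^-.
\]
We define $\Omega(V,\pi)$ to be the space of restrictions to $\cD_V$ of the forms in $\Omega(W,\pi)$.

These forms are theta lifts for the unitary dual pair. Indeed, $W=V\otimes_ED$ is the symplectic space of the pair $\U(V)\times\U(D)$, and \eqref{eq:Theta} is a theta integral over $\SU(D)=D^1$. By comparing characters of the center of $\GL(L_v^+)\times\GL(L_v^-)$, one sees that restriction retains only the summand $\Sym^{q_v-1}L_v^+\otimes\Sym^{p_v-1}L_v^-$ of $\Sym^lL_v$. The corresponding vectors \eqref{eq:harmonic} are joint harmonics for $\U(p_v,q_v)\times\U(2)$; cf.\ \cite{Anderson}.

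\begin{prop}\label{prop:restrict}
The space $\Omega(V,\pi)$ is nonzero.
\end{prop}
\begin{proof}
Fix a point $o\in\cD_V$. The space $\Omega(W,\pi)$ is nonzero and stable under $G(F)$, which is dense in $G(F_\infty)$. So the values of its elements at $o$ span a nonzero subspace of the fiber $\cE_o$ that is stable under the stabilizer of $o$. Since $\cE_o$ is irreducible, they span all of $\cE_o$.

It remains to show that $\iota$, followed by restriction, is nonzero at each $v$. Since $p_v,q_v\geq1$, we can choose $x=x^++x^-\in L_v$ with both components nonzero. The restriction of $x\wedge y$ is $x^+\otimes y^--y^+\otimes x^-$, which vanishes only for $y\in\C x$. Hence the $n-1$ one-forms on the right side of \eqref{eq:iota} remain linearly independent on $\cD_V$.
\end{proof}

\begin{thm}\label{thm:main}
The space $\Omega(V,\pi)$ is nonzero. For every nonzero $\omega\in\Omega(V,\pi)$, and at sufficiently small level, there is a unique isomorphism of motives
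\[
M^+\xrightarrow{\ \sim\ }\langle[\omega]\rangle\subset h^w(S_V)
\]
that sends $e$ to $[\omega]$. If $\pi$ is non-exceptional, then $M^+=M(\pi,B_1)\otimes M(\pi,B_2)(-dr)$.
\end{thm}
\begin{proof}
The first claim is Proposition \ref{prop:restrict}. Choose a form in $\Omega(W,\pi)$ that restricts to $\omega$. Compose the morphism of Theorem \ref{thm:W} with pullback along $S_V\to\overline S_W$. The result sends $e$ to $[\omega]$. The form $\omega$ extends to a smooth compactification of $S_V$, so $[\omega]\neq0$. Since $M^+$ is irreducible, the morphism is injective. The last claim was shown in (\ref{sss:M}).
\end{proof}

\subsubsection{}
Theorem \ref{thm:A} is contained in Theorem \ref{thm:main}. Theorem \ref{thm:C} follows as well, because $M^+$ depends on $V$ only through $\det V$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose a CM extension $E/F$ in which no place of ramification of $B_1$ or $B_2$ splits. Let $D$ be the quaternion algebra with $[D]=[B_1]+[B_2]$. It is totally definite and contains $E$. Write $B_1=(E/F,c)$, and let $V$ be the diagonal hermitian space with entries $1,-1,\dots,1,-1,1,-c$. Then $V$ has the stated signatures, and \eqref{eq:Bi} recovers $B_1$ and $B_2$.

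By Theorem \ref{thm:main}, there is a nonzero morphism $M\to h^w(S_V)$ with complex coefficients. The motive $M$ has coefficients in $k$, and morphisms commute with extension of coefficients. So there is also a nonzero morphism with coefficients in $k$. It is injective because $M$ is absolutely irreducible. Let $\xi$ be the motivated cycle that defines it. The varieties that define the two motives descend to $\overline\Q$, so (1) and (2) follow from (\ref{sss:andre}).
\end{proof}

\end{document}
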